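\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\J}{\mathbb J}
\newcommand{\TT}{\mathbf T}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\sq}{\square}
\newcommand{\im}{\mathop{\rm Im}\nolimits}
\newcommand{\meas}{\mathop{\rm meas}\nolimits}
\newcommand{\diag}{\mathop{\rm diag}\nolimits}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{Lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Def}{Definition}
\numberwithin{equation}{section}

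\title{Large KAM tori of the focusing NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a KAM theorem for the focusing NLS equation on the circle, with no restriction on the size of the solutions. In every regular family of finite gap tori of dimension $n\ge2$, stable or unstable, a set of tori of asymptotically full measure survives the perturbation $\eps f(x,|u|^2)u$. As a consequence, linearly stable quasi-periodic solutions of the perturbed equation become dense in $H^N$ as $\eps\to0$. The main step is to show that the frequencies are non-degenerate on every component of the space of spectral curves, including those which stay away from the zero potential.
\end{abstract}

\section{Introduction}
In this paper we ask which invariant tori of an integrable PDE survive a Hamiltonian perturbation when the Lax operator is not selfadjoint. KAM theory needs two facts about a family of tori. The linearized equation must be reducible to constant coefficients, and the frequencies must depend on the torus in a non-degenerate way. For KdV and the defocusing NLS equation, global Birkhoff coordinates give the first fact. The second can be checked near the zero solution and propagated by analyticity. In the non-selfadjoint case there are no global coordinates, tori can be unstable, and a family of tori need not come near zero.

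\medskip

We treat the perturbed focusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
iu_t+u_{xx}+2|u|^2u=\eps f(x,|u|^2)\,u,\qquad x\in\T=\R/\Z,
\end{equation}
where $f:\T\times\R\to\R$ is real analytic. For $\eps=0$ this is the focusing NLS equation (fNLS). Its Lax operator is the Zakharov-Shabat operator
\[
L(u)=i\sigma_3\partial_x-i\begin{pmatrix}0&u\\ \bar u&0\end{pmatrix},\qquad \sigma_3=\diag(1,-1).
\]
The eigenvalues of $L(u)$ with boundary conditions $\psi(1)=\pm\psi(0)$ are called periodic. We recall from Kappeler, Lohrmann and Topalov \cite{KLT} that they are symmetric under complex conjugation and that the real ones have geometric multiplicity two. By the Counting Lemma of \cite{KLT}, for $j_0$ large each disk $|\lambda-\pi j|<\pi/4$ with $|j|\ge j_0$ contains two of them, and there are $4j_0-2$ others. A potential is {\em standard} if its real periodic eigenvalues are double and all others are simple. It is proved in \cite{KLT} that the standard potentials form an open, dense and path connected set. We also allow double eigenvalues off the real axis.

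\begin{Def}
A potential $u$ is a {\em regular $n$-gap potential} if $L(u)$ has exactly $2n$ simple periodic eigenvalues and all other periodic eigenvalues have algebraic and geometric multiplicity two. We write $R$ for the monic polynomial whose roots are the simple eigenvalues, and $\cB_n$ for the set of polynomials obtained in this way.
\end{Def}

The set $\cB_n$ is a real analytic manifold of dimension $n$ (Section \ref{s:setup}). The potentials with a given $R\in\cB_n$ form a torus $\{U(\theta,R)\,|\,\theta\in\TT^n\}$, where $\TT^n=\R^n/2\pi\Z^n$, and the fNLS flow on it is $\theta\mapsto\theta+\omega(R)t$. The angles depend on a choice of cuts, which we make locally on $\cB_n$. Let $d(R)$ be the number of non-real double eigenvalues. It is locally constant, and it vanishes precisely for standard potentials. Our main result is the following.

\begin{thm}\label{main}
Let $n\ge2$ and $N\ge1$ be integers and let $\cK\subseteq\cB_n$ be compact. There are compact sets $\cK_\eps\subseteq\cK$ with
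\[
\meas(\cK\setminus\cK_\eps)\to0\quad\mbox{as }\eps\to0
\]
such that for each $R\in\cK_\eps$ there exist a real analytic immersion $U_\eps:\TT^n\to H^N(\T,\C)$ and a vector $\omega_\eps\in\R^n$ with the following properties.

(i) For every $\theta$, $t\mapsto U_\eps(\theta+\omega_\eps t)$ solves \eqref{nls}. Moreover $k\cdot\omega_\eps\neq0$ for all $k\in\Z^n\setminus\{0\}$ with $\sum k_\nu=0$.

(ii) $\sup_\theta\|U_\eps(\theta)-U(\theta,R)\|_{H^N}+|\omega_\eps-\omega(R)|\le|\eps|^{1/4}$.

(iii) The linearization of \eqref{nls} along these solutions has exactly $d(R)$ positive Lyapunov exponents, counted with multiplicity. If $d(R)=0$, its solutions grow at most polynomially.
\end{thm}

We call the solutions {\em linearly stable} in the case $d(R)=0$. For every $n\ge2$ there are families with $d=0$ and families with $d$ arbitrarily large (Appendix B). The stable ones accumulate on the whole phase space.

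\begin{cor}\label{dense}
Let $N\ge1$ and let $\mathcal O\subseteq H^N(\T,\C)$ be open and non-empty. For all sufficiently small $|\eps|$, equation \eqref{nls} has a linearly stable quasi-periodic solution with initial value in $\mathcal O$.
\end{cor}

The proof of Theorem \ref{main} rests on a property of the unperturbed equation. Each double eigenvalue $\lambda_j$ carries a normal frequency $\Omega_j$, which is in general complex when $\lambda_j$ is not real. Let $\cM=\int_0^1|u|^2dx$ and $\one=(1,\dots,1)$.

\begin{thm}\label{nondeg}
Let $n\ge2$. Every point of $\cB_n$ has a connected neighborhood on which the following holds.

(i) Outside a proper analytic subset, $R\mapsto\omega+4\cM\one$ is a local diffeomorphism.

(ii) Let $(k,l)\ne0$ be an integer vector such that $l$ has at most two non-zero entries and $\sum k_\nu+\sum l_j=0$. Then $k\cdot\omega+l\cdot\Omega$ is not constant.
\end{thm}

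\begin{rem}
Small potentials are standard, so a component of $\cB_n$ with $d>0$ stays away from zero. Theorem \ref{nondeg} therefore cannot be read off from the normal form at the origin, and our proof is local on $\cB_n$. The term $4\cM\one$ and the condition $\sum k_\nu+\sum l_j=0$ are harmless because \eqref{nls} is invariant under $u\mapsto e^{i\beta}u$. We make no claim for perturbations which break this symmetry.
\end{rem}

In Section \ref{s:setup} we describe the finite gap tori and their deformations. In Section \ref{s:main} we construct symplectic coordinates near a single torus and prove Theorem \ref{main} and Corollary \ref{dense}. Birkhoff coordinates are not needed for this construction. Theorem \ref{nondeg} is proved in Section \ref{s:nondeg}. Appendix A contains, with its proof, the abstract KAM theorem we use. It allows finitely many hyperbolic directions and infinitely many asymptotically double frequencies. Appendix B contains examples.

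\medskip

Large finite gap tori are known to persist for KdV \cite{Ku,KP} and for the defocusing NLS equation \cite{GK,KLi,BKM}. The closest result is that of Berti, Kappeler and Montalto \cite{BKM}, who treat $x$-dependent perturbations of finite smoothness in the defocusing case. For the focusing sign, the KAM theorems known to us concern small solutions; see \cite{KuP,Bo,GY}. Birkhoff coordinates for fNLS were constructed near zero in \cite{KLTZ}, and near potentials with simple spectrum by Kappeler and Topalov \cite{KT}, building on \cite{KLT}.

Several ideas used below come from elsewhere. The link between non-real double eigenvalues and instabilities goes back to \cite{EFM,LM}. The use of squared eigenfunctions as Floquet solutions in KAM theory is due to Kuksin \cite{Ku}, and our coordinates resemble those of Berti and Bolle \cite{BB}. Varying one abelian integral while another is kept fixed is Krichever's method \cite{Kr,BK}, and the isoperiodic deformations are those of Grinevich and Schmidt \cite{GS}. The iteration in Appendix A follows P\"oschel \cite{Po}, with $2\times2$ blocks as in \cite{CY} and a simple substitute for the T\"oplitz-Lipschitz property of \cite{EK}.

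\section{Set-up}\label{s:setup}

In this section we fix notation, recall the classical description of finite gap solutions and prove two lemmas. A prime on a function of $\lambda$ denotes $\partial_\lambda$.

\medskip

\noindent{\it Hamiltonian structure:}
We treat $u$ and $v=\bar u$ as independent and work in $H^s_c=H^s\times H^s$. A pair $(u,v)$ is {\em real} if $v=\bar u$. Put
\[
\varpi\big((u,v),(\hat u,\hat v)\big)=i\int_0^1(u\hat v-v\hat u)\,dx,\qquad \varpi(X_h,\cdot)=dh .
\]
Equation \eqref{nls} has the Hamiltonian $\cH+\eps\cP$, where
\[
\cH=\int_0^1(u_xv_x-u^2v^2)\,dx,\qquad \cP=\int_0^1\!\int_0^{uv}f(x,\rho)\,d\rho\,dx .
\]
Both are invariant under the flow $e^{-i\beta\sigma_3}$ of $\cM=\int_0^1uv\,dx$.

\medskip

\noindent{\it Lax pair:}
The fNLS equation is the compatibility condition of
\begin{equation}\label{lax}
\psi_x=\begin{pmatrix}-i\lambda&u\\-v&i\lambda\end{pmatrix}\psi,\qquad
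\psi_t=\begin{pmatrix}-2i\lambda^2+iuv&2\lambda u+iu_x\\-2\lambda v+iv_x&2i\lambda^2-iuv\end{pmatrix}\psi .
\end{equation}
The first equation is $L\psi=\lambda\psi$. Let $M(\lambda)$ be its Floquet matrix and $\Delta={\rm tr}\,M$. The periodic eigenvalues are the zeros of $\Delta^2-4$, with the same multiplicities \cite{KLT}. A direct computation shows that if $\psi$ solves \eqref{lax}, then $\psi^\sq:=(\psi_1^2,-\psi_2^2)$ solves the linearized fNLS equation. If $\psi$ and $\hat\psi$ solve the first equation at $\lambda$ and $\hat\lambda$, and $\psi\wedge\hat\psi=\psi_1\hat\psi_2-\psi_2\hat\psi_1$, then
\begin{equation}\label{wr}
(\lambda-\hat\lambda)\,\varpi(\psi^\sq,\hat\psi^\sq)=\tfrac12\big[(\psi\wedge\hat\psi)^2\big]_{x=0}^{x=1}.
\end{equation}

\medskip

\noindent{\it Abelian integrals:}
Let $R$ be a real monic polynomial with $2n$ simple non-real roots $E_\nu,\bar E_\nu$. Join $\bar E_\nu$ to $E_\nu$ by disjoint smooth arcs $\Gamma_\nu$, each symmetric under conjugation, and put $\Gamma=\bigcup\Gamma_\nu$. Let $\gamma_\nu$ be a tight counterclockwise contour around $\Gamma_\nu$. Let $w\sim\lambda^n$ be the branch of $\sqrt R$ on $\C\setminus\Gamma$, and let $\Sigma$ be the compact Riemann surface $w^2=R(\lambda)$. The map
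\begin{equation}\label{per}
A\mapsto\Big(\oint_{\gamma_\nu}\frac{A\,d\lambda}{w}\Big)_{1\le\nu\le n}
\end{equation}
is an isomorphism from the polynomials of degree at most $n-1$ onto $\C^n$. Indeed, if all these periods vanish, then $A\,d\lambda/w$ has no residue at infinity, so it is a holomorphic differential on $\Sigma$ with vanishing $a$-periods.

Hence there are unique polynomials $P,Q$, of degrees $n$ and $n+1$, and unique single valued functions $p,q$ on $\C\setminus\Gamma$, such that
\[
p'=P/w,\quad q'=Q/w,\qquad p=\lambda+O(\lambda^{-1}),\quad q=2\lambda^2+O(\lambda^{-1}).
\]
We say that a function $h$ has {\em constant jumps} if near each $\Gamma_\nu$ it is a constant, denoted $h(E_\nu)$, plus $w$ times a holomorphic function. Both $p$ and $q$ have constant jumps. Put
\[
\kappa_\nu=2p(E_\nu),\qquad\omega_\nu=2q(E_\nu).
\]
These numbers are real by symmetry. All these objects are holomorphic in the $2n$ roots of $R$, viewed as independent complex variables.

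\medskip

\noindent{\it Finite gap potentials:}
The next proposition is the classical theory of finite gap solutions; see \cite{IK,Pr} and \cite[Chapter 4]{BBEIM}. We state it in the planar form of \cite{KS}, where $m$ is expressed by theta functions.

\begin{pr}\label{fg}
(i) For $\theta\in\TT^n$ there is a unique $2\times2$ matrix $m(\lambda,\theta)={\rm Id}+m_1(\theta)/\lambda+\dots$ which is holomorphic off $\Gamma$, is $O(|\lambda-E|^{-1/4})$ at each root $E$ of $R$, and whose left and right boundary values satisfy
\[
m_+=m_-\begin{pmatrix}0&ie^{-i\theta_\nu}\\ ie^{i\theta_\nu}&0\end{pmatrix}\quad\mbox{on }\Gamma_\nu .
\]
One has $\det m=1$ and $m(\bar\lambda,\theta)^*=m(\lambda,\theta)^{-1}$. The function $m$ extends holomorphically, with locally uniform bounds, to nearby complex values of $\theta$ and of the roots of $R$.

(ii) The pair $(u,v)=2i\big((m_1)_{12},(m_1)_{21}\big)(\theta+\kappa x+\omega t)$ is a real solution of fNLS, and $\Psi=m(\lambda,\theta+\kappa x+\omega t)\,e^{-i(px+qt)\sigma_3}$ solves \eqref{lax}.

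(iii) Every regular $n$-gap potential with polynomial $R$ is of this form at $t=0$, and then $\kappa\in2\pi\Z^n$.
\end{pr}

Let $U(\theta,R)$ be the pair in (ii) at $t=0$, viewed as a function of $x$. By uniqueness,
\begin{equation}\label{gauge}
m(\lambda,\theta+\beta\one)=e^{-i\beta\sigma_3/2}m(\lambda,\theta)e^{i\beta\sigma_3/2},\qquad U(\theta+\beta\one)=e^{-i\beta\sigma_3}U(\theta).
\end{equation}
If $\kappa\in2\pi\Z^n$, then $U$ is $1$-periodic and
\begin{equation}\label{floq}
M=m\,e^{-ip\sigma_3}m^{-1},\qquad\Delta^2-4=-4\sin^2p,\qquad p=\lambda+\frac{\cM}{2\lambda}+O(\lambda^{-2}).
\end{equation}
The last formula is the first trace formula. It follows by expanding $\psi_2/\psi_1$ in powers of $1/\lambda$. By \eqref{floq}, $U$ is regular if and only if $P$ does not vanish at any periodic eigenvalue. This is an open condition, because $p'\to1$ at infinity. So $\cB_n$ is locally a level set of $\kappa$. We deform the arcs slightly so that they avoid the roots of $P$ and the double eigenvalues.

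\medskip

\noindent{\it Deformations:}
We write $\delta$ for the derivative, at fixed $\lambda$, along a complex tangent vector.

\begin{Lm}\label{def}
The set $\cB_n$ is a real analytic manifold of dimension $n$. At each point of its local complexification, $\delta\mapsto A:=w\,\delta p$ is an isomorphism from the tangent space onto the polynomials of degree at most $n-1$. Each periodic eigenvalue $\lambda_*$ moves according to
\begin{equation}\label{move}
\delta\lambda_*=-A(\lambda_*)/P(\lambda_*).
\end{equation}
\end{Lm}

\begin{proof}
Let $\delta\kappa=0$. Near $\Gamma_\nu$ write $p=\kappa_\nu/2+wg$ with $g$ holomorphic. Then
\[
A=\tfrac12g\,\delta R+R\,\delta g,\qquad P=\tfrac12gR'+Rg'.
\]
Thus $A$ is entire and $O(\lambda^{n-1})$, and \eqref{move} holds at the roots of $R$. In particular $\delta\mapsto A$ is injective on $\ker d\kappa$. This kernel has dimension at least $n$. Hence its dimension is $n$, the map $\delta\mapsto A$ is bijective, and $\kappa$ is a submersion. At a double eigenvalue, \eqref{move} follows by differentiating $p(\lambda_*)={\rm const}$.
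\end{proof}

\noindent{\it Normal frequencies:}
The double eigenvalues are simple zeros of $\sin p$. They depend analytically on $R$, and the real ones stay real. By the Counting Lemma they can be listed as $\lambda_j$, $j\in\J:=\Z\setminus\{1,\dots,n\}$, so that $\lambda_j$ is real and $p(\lambda_j)=\pi j$ for large $|j|$. Define $\bar j$ by $\lambda_{\bar j}=\overline{\lambda_j}$ and put
\[
\Omega_j=2q(\lambda_j).
\]
Inverting $p$ near infinity, we see that for large $|j|$ the number $1/\lambda_j$ is a holomorphic function of $1/j$ and $R$. By \eqref{floq},
\begin{equation}\label{asym}
\Omega_j+4\cM=(2\pi j)^2+O(1/|j|),
\end{equation}
uniformly on a complex neighborhood of a given point of $\cB_n$.

\medskip

\noindent{\it Symplectic relations:}
Let $\psi_j^+,\psi_j^-$ be the first and second column of $\Psi$ at $\lambda=\lambda_j$, $t=0$. They are periodic or antiperiodic.

\begin{Lm}\label{rel}
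Let $\delta$ be tangent to $\TT^n\times\cB_n$ and let $A=w\,\delta p$. Then

(i) $\varpi(\partial_{\theta_\nu}U,\delta U)=\frac1{\pi i}\oint_{\gamma_\nu}A\,d\lambda/w$;

(ii) $\varpi\big((\psi^\pm_j)^\sq,\delta U\big)=0$;

(iii) $\varpi\big((\psi^+_j)^\sq,(\psi^-_j)^\sq\big)=-ip'(\lambda_j)$, and squares with different indices $j$ are $\varpi$-orthogonal.
\end{Lm}

\begin{proof}
If the matrix in the first equation of \eqref{lax} is varied by a traceless matrix $X(x)$, then the variation $\dot M$ of $M$ satisfies
\begin{equation}\label{var}
\Psi(1)^{-1}\,\dot M\,\Psi(0)=\int_0^1\Psi^{-1}X\Psi\,dx .
\end{equation}
Put $G=m\sigma_3m^{-1}$, evaluated at $\theta+\kappa x$. The $(1,1)$ entry of \eqref{var} reads $-i\dot p=\frac12\int_0^1{\rm tr}(GX)\,dx$. Varying first $\lambda$ and then the potential gives
\begin{equation}\label{dp}
p'=\int_0^1G_{11}\,dx,\qquad\varpi\big((G_{12},G_{21}),\delta U\big)=-2\,\delta p .
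\end{equation}
The function $(\partial_{\theta_\nu}m)m^{-1}$ vanishes at infinity and has integrable singularities. Its only jump is $-iG_-$, across $\Gamma_\nu$, and $G_+=-G_-$. The Plemelj formula gives $\partial_{\theta_\nu}m_1=\frac1{4\pi}\oint_{\gamma_\nu}G\,d\lambda$. Together with \eqref{dp} this proves (i).

At $\lambda_j$ we have $e^{-ip\sigma_3}=\pm{\rm Id}$, so $m^{-1}\delta M\,m$ is diagonal by \eqref{floq}. The off-diagonal entries on the right of \eqref{var} are non-zero constant multiples of $\varpi((\psi_j^\pm)^\sq,\delta U)$. This proves (ii).

Since $\psi^+_j\wedge\psi^-_j=1$, the first pairing in (iii) equals $-i\int_0^1G_{11}dx$. The remaining pairings vanish by \eqref{wr}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:main}

In this section we deduce Theorem \ref{main} from Theorem \ref{nondeg} and Theorem \ref{kam}. We use the spaces $Z_s$, the class of operators $\cA$, the domains $D(s,r)$, the norms $\|\cdot\|_{s,r}$ and the jets $h^T$ defined at the beginning of Appendix A.

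For $c\in\R$ put
\[
\tilde\cH=\cH+2\cM^2+c\cM,\qquad\tilde\omega=\omega+(4\cM+c)\one,\qquad\tilde\Omega_j=\Omega_j+4\cM+c .
\]
By Theorem \ref{nondeg}, for almost every $R_0\in\cB_n$ the map $\tilde\omega$ is a local diffeomorphism at $R_0$, and none of the countably many functions in Theorem \ref{nondeg}(ii) vanishes at $R_0$. Fix such an $R_0$. For $c$ outside a countable set we then have
\begin{equation}\label{nonres}
k\cdot\tilde\omega(R_0)+l\cdot\tilde\Omega(R_0)\ne0\qquad\mbox{for all }(k,l)\neq0\mbox{ with }\textstyle\sum|l_j|\le2 .
\end{equation}
We fix such a $c$ and use $\xi=\tilde\omega$ as a coordinate on $\cB_n$ near $R_0$, with $\xi_0=\tilde\omega(R_0)$.

\medskip

We first build a symplectic frame along each torus. By Lemma \ref{def}, \eqref{per} and Lemma \ref{rel}(i), the vectors $\partial_{\theta_\nu}U$ are mutually $\varpi$-orthogonal, and there are real analytic vector fields $\delta_\nu$ on $\cB_n$ such that $\big(\varpi(\partial_{\theta_\nu}U,\delta_{\nu'}U)\big)$ is the identity matrix. The vectors
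\[
V_\nu=\delta_\nu U-\tfrac12\sum_{\nu'}\varpi(\delta_\nu U,\delta_{\nu'}U)\,\partial_{\theta_{\nu'}}U
\]
have the same pairings with $\partial_\theta U$, and are mutually $\varpi$-orthogonal. In the normal directions put
\[
\Xi_j^\pm=\pm p'(\lambda_j)^{-1/2}(\psi^\pm_j)^\sq,\qquad\Xi z=\sum_{j\in\J}(z_j^+\Xi_j^++z_j^-\Xi_j^-).
\]
We take conjugate square roots for $j$ and $\bar j$, and the positive root when $\lambda_j$ is real and $p'(\lambda_j)>0$. For the finitely many real $\lambda_j$ with $p'(\lambda_j)<0$ we use $|p'(\lambda_j)|^{-1/2}$, exchange $\Xi_j^+$ and $\Xi_j^-$, and replace $\tilde\Omega_j$ by $-\tilde\Omega_j$. This does not affect \eqref{nonres}.

By Lemma \ref{rel}, $\varpi(\Xi z,\Xi\hat z)=\varpi_0(z,\hat z)$, and the range of $\Xi$ is $\varpi$-orthogonal to $\partial_\theta U$ and $V$. By the symmetry of $m$, $\Xi$ maps real vectors to real vectors. Let
\[
\mathcal Fz=\Big(\sum z_j^+e^{-2\pi ijx},\ \sum z_j^-e^{2\pi ijx}\Big),
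\]
and let $\cN^0$ be the diagonal operator which multiplies $z_j^\pm$ by $\mp i\tilde\Omega_j$.

\begin{Lm}\label{frame}
For $(\theta,\xi)$ in a complex neighborhood of $\TT^n\times\{\xi_0\}$ the following holds.

(i) For each $s\in\R$, $\Xi-\mathcal F$ is a bounded holomorphic function with values in the bounded operators $Z_s\to H_c^{s+1}$.

(ii) The map $(\hat\theta,\hat y,z)\mapsto\partial_\theta U\,\hat\theta+V\hat y+\Xi z$ is an isomorphism from $\C^{2n}\times Z_N$ onto $H^N_c$.

(iii) $\xi\cdot\partial_\theta\Xi+\Xi\cN^0=dX_{\tilde\cH}(U)\,\Xi$.
\end{Lm}

\begin{proof}
(i) As $m$ is holomorphic at $\lambda=\infty$, for $|j|\ge j_0$ we have
\[
\Xi_j^+=e^{-2\pi ijx}\Big((1,0)+\sum_{r\ge1}j^{-r}b_r(\theta+\kappa x,\xi)\Big),
\]
where the $b_r$ are holomorphic and $|b_r|\le C^r$ on a fixed complex domain. The same holds for $\Xi_j^-$, with $e^{2\pi ijx}$ and $(0,1)$. Take $j_0>2C$. By Cauchy's estimates, the $r$-th term defines an operator $Z_s\to H_c^{s+1}$ of norm at most $C_s2^{-r}$. The finitely many remaining $\Xi_j^\pm$ are smooth functions of $x$.

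(ii) The range of $\mathcal F$ has codimension $2n$, so by (i) the map is Fredholm of index zero. It is injective because the pull-back of $\varpi$ is non-degenerate.

(iii) Before the exchange of signs, $e^{\mp i\Omega_jt}\Xi_j^\pm(\theta+\omega t)$ solves the linearized fNLS equation. The solutions of $\tilde\cH$ are obtained from those of $\cH$ by applying $e^{-i(4\cM+c)t\sigma_3}$. We have $d\cM(\Xi z)=0$, because $X_\cM=\one\cdot\partial_\theta U$. Finally, \eqref{gauge} gives $e^{-i\beta\sigma_3}\Xi_j^\pm(\theta)=e^{\mp i\beta}\Xi_j^\pm(\theta+\beta\one)$. Hence $\Xi(\theta+\xi t)e^{t\cN^0}z$ solves the linearized equation of $\tilde\cH$, which is (iii).
\end{proof}

\begin{pr}\label{nf}
There are $s_0,r_0>0$ and real symplectic local diffeomorphisms $\Phi:D(s_0,r_0)\to H_c^N$, holomorphic in $\xi$ near $\xi_0$, such that $\Phi(\theta,0,0)=U(\theta)$ and
\[
\tilde\cH\circ\Phi=e(\xi)+\xi\cdot y+\sum_{j\in\J}\tilde\Omega_jz_j^+z_j^-+h_3 .
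\]
Here $h_3^T=0$, and $\|h_3\|_{s_0,r_0}$ and $\|\cP\circ\Phi\|_{s_0,r_0}$ are finite.
\end{pr}

\begin{proof}
Put $\zeta=V(\theta)\tilde y+\Xi(\theta)z$. By Lemma \ref{frame}(ii), $(\theta,\tilde y,z)\mapsto U+\zeta$ is a local diffeomorphism near $\tilde y=0$, $z=0$. It pulls back the primitive $\frac12\varpi(\cdot,d\,\cdot)$ of $\varpi$ to
\[
\tfrac12\varpi(U,dU)+\tfrac12d\,\varpi(U,\zeta)+\varpi(\zeta,dU)+\tfrac12\varpi(\zeta,d\zeta).
\]
The first two terms are closed. The sum of the last two is $-y\cdot d\theta+\frac12\varpi_0(z,dz)$, where
\begin{equation}\label{y}
y_\nu=\tilde y_\nu-\tfrac12\varpi(\zeta,\partial_{\theta_\nu}\zeta).
\end{equation}
So $(\theta,y,z)$ are symplectic coordinates. We solve \eqref{y} for $\tilde y$ and obtain $\Phi$.

Call a function {\em admissible} if its norm is finite on some domain $D(s,r)$. Define $\Xi^\dagger$ by $\varpi_0(\Xi^\dagger g,z)=\varpi(g,\Xi z)$, so that $\Xi^\dagger\Xi={\rm Id}$. By Lemma \ref{frame}(i) and duality, $\Xi^\dagger-\mathcal F^\dagger$ gains one derivative.

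Let $B$ be multiplication by a matrix function of class $H^N$. A $2\times2$ diagonal block of $\mathcal F^\dagger B\mathcal F$ consists of a mean value on its diagonal and of Fourier coefficients of order $\pm2j$ off it. Hence $\mathcal F^\dagger B\mathcal F\in\cA$. The difference $\Xi^\dagger B\Xi-\mathcal F^\dagger B\mathcal F$ is the sum of an operator $Z_N\to Z_{N+1}$ and an operator $Z_{N-1}\to Z_N$. Therefore $\Xi^\dagger B\Xi\in\cA$.

Put $\cH_2=\int_0^1u_xv_x\,dx$. The differentials of $X_\cP$ and $X_{\tilde\cH-\cH_2}$ are multiplication operators, up to a term of rank one. So $\cP(U+\zeta)$ and $(\tilde\cH-\cH_2)(U+\zeta)$ are admissible functions of $(\theta,\tilde y,z)$. By Lemma \ref{frame}(iii),
\[
\Xi^\dagger dX_{\cH_2}\Xi-\cN^0=\Xi^\dagger\big(\xi\cdot\partial_\theta\Xi-dX_{\tilde\cH-\cH_2}(U)\,\Xi\big)\in\cA .
\]
Since $U$ and $V$ are smooth in $x$, the function $\cH_2(U+\zeta)-\sum\tilde\Omega_jz_j^+z_j^-$ is admissible too.

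The right side of \eqref{y} is admissible, with $z$-Hessian $\Xi^\dagger\partial_{\theta_\nu}\Xi$. By implicit differentiation, $\tilde y(\theta,y,z)$ is admissible. By the chain rule \eqref{chain}, substituting it preserves admissibility. This proves the two bounds.

It remains to compute the jet. The torus $y=0$, $z=0$ is invariant with frequency $\xi$. So on it the $\theta$- and $z$-derivatives of $\tilde\cH\circ\Phi$ vanish, and the $y$-derivative is $\xi$. By Lemma \ref{frame}(iii), $(0,0,e^{t\cN^0}z)$ solves the linearized equation. So the $z$-Hessian on the torus is $\cN^0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $h=h_3+\eps\,\cP\circ\Phi$ and $r=|\eps|^{1/3}$. By \eqref{scale},
\[
\|h\|_{s_0,r}\le C(r+|\eps|r^{-2})=2C|\eps|^{1/3}.
\]
By \eqref{asym} and \eqref{nonres}, Theorem \ref{kam} applies on a small ball $\Pi$ around $\xi_0$. For $\xi$ in a closed subset whose complement has measure tending to zero, it gives a map $\phi$, a frequency $\omega^*$ and an operator $\cN^*$. Put $U_\eps(\theta)=\Phi\circ\phi(\theta,0,0)$. Then $U_\eps(\theta+\omega^*t)$ is a solution for the Hamiltonian $\tilde\cH+\eps\cP$. Moreover $U_\eps-U$, on a complex strip, and $\omega^*-\xi$ are $O(|\eps|^{3/10})$. In the coordinates $\Phi\circ\phi$ the linearized equation reads
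\begin{equation}\label{lin}
\dot{\hat y}=0,\qquad\dot{\hat z}=\cN^*\hat z+B_1\hat y,\qquad\dot{\hat\theta}=B_2\hat y+B_3\hat z,
\end{equation}
with bounded quasi-periodic coefficients $B_1,B_2,B_3$.

We now return to the Hamiltonian $\cH+\eps\cP$. Since $\omega^*$ is non-resonant, the first integral $\cM$ is constant on the torus. Hence the vector field $X_\cM=(\hat\theta,\hat y,\hat z)$ along the torus has $\hat y=0$. By gauge invariance it solves \eqref{lin}, so $\omega^*\cdot\partial_\theta\hat z=\cN^*\hat z$. By \eqref{limit}, $\hat z=0$, and then $\hat\theta$ is constant. Thus
\[
e^{-i\beta\sigma_3}U_\eps(\theta)=U_\eps(\theta+\beta\hat\theta).
\]
As $U_\eps$ is $C^1$-close to the immersion $U$, the vector $\hat\theta$ is close to $\one$ and $U_\eps$ is injective on balls of a fixed radius. Taking $\beta=2\pi$ gives $\hat\theta=\one$. Statements (i) and (ii) follow, with
\[
\omega_\eps=\omega^*-\big(4\cM(U_\eps)+c\big)\one .
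\]

The two linearized flows differ by an isometry and by a term of rank one which grows linearly in $t$. So we may read off (iii) from \eqref{lin}. The operator $\cN^*$ is skew-adjoint on all blocks except those of $z_j^\pm$ with $j\neq\bar j$. For such $j$ we have $\tilde\Omega_{\bar j}=\overline{\tilde\Omega_j}$, so \eqref{nonres} gives $\im\tilde\Omega_j\neq0$ on $\Pi$ if $\Pi$ is small. Each of these $d(R)$ indices therefore contributes one positive and one negative exponent. This proves (iii).

Finally, countably many balls $\Pi$ cover almost all of $\cK$. Let $\cK_\eps$ be the union of the sets just constructed in the first $J(\eps)$ balls, intersected with $\cK$, where $J(\eps)\to\infty$ sufficiently slowly.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
By \cite[Corollary 1.1(iii) and Theorem 1.2]{KT}, the standard potentials with finitely many simple eigenvalues are dense in $H^N$. They are regular and have $d=0$. Those with $n\le1$ are plane waves or zero, and form a nowhere dense set. So $U(\theta,R_0)\in\mathcal O$ for some $\theta$, some $n\ge2$ and some $R_0\in\cB_n$ with $d(R_0)=0$. Apply Theorem \ref{main} to a small compact neighborhood of $R_0$.
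\end{proof}

\section{Proof of Theorem \ref{nondeg}}\label{s:nondeg}

In this section we work on a small connected complexification of $\cB_n$. Put $\tilde q=q+2\cM$. For a tangent vector $\delta$ with polynomial $A$, consider
\[
\chi=\delta\tilde q-\frac{Q}{P}\,\delta p=\delta\tilde q-\frac{QA}{Pw}.
\]
This is the variation of $\tilde q$ at fixed $p$. It has the following properties.
\begin{itemize}
\item[(a)] Off $\Gamma$, its only poles are those of $-QA/(Pw)$.
\item[(b)] $\chi=O(\lambda^{-1})$ at infinity. Indeed, by \eqref{floq} both terms tend to $2\,\delta\cM$.
\item[(c)] $\chi$ has constant jumps, with $2\chi(E_\nu)=\delta(\omega_\nu+4\cM)$. Moreover $2\chi(\lambda_j)=\delta(\Omega_j+4\cM)$.
\end{itemize}
For (c), write $\tilde q=\omega_\nu/2+2\cM+wg$ near $\Gamma_\nu$. As in Lemma \ref{def}, the function $w\,\delta(wg)$ is holomorphic, and equals $-Q(E)\,\delta E$ at each endpoint $E$. By \eqref{move}, $QA/P$ has the same value there. So their difference is divisible by $R=w^2$. The formula at $\lambda_j$ follows directly from \eqref{move}.

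The key point is that $dp$ and $dq$ cannot have a common zero along a whole family.

\begin{Lm}\label{coprime}
Let $n\ge2$. Outside a proper analytic subset, the roots of $P$ are simple and $Q$ does not vanish at any of them.
\end{Lm}

\begin{proof}
Suppose that the discriminant of $P$ vanishes identically. On some open set $P$ then has a multiple root $\alpha$ which depends holomorphically on the parameters. Hence $(A/w)'=\delta p'$ vanishes at $\alpha$ for every $A$. The choice $A=\lambda-\alpha$ gives a contradiction.

Next suppose that $Q(\alpha)\equiv0$ on an open set, for a simple root $\alpha$ of $P$. Let $\delta$ be the vector field with $A=P/(\lambda-\alpha)$. Then $\chi$ has no poles. By (b) and (c), $w\chi'$ is a polynomial of degree at most $n-2$, and $\oint_{\gamma_\nu}\chi'd\lambda=0$ for all $\nu$. By \eqref{per} and (b), $\chi=0$. Hence the derivation
\[
\mathcal D=\delta-\frac1{\lambda-\alpha}\,\partial_\lambda
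\]
annihilates both $p$ and $\tilde q$. Since $\mathcal Dp=0$, it commutes with $d/dp=(1/p')\partial_\lambda$. So the functions $v_r=(d/dp)^r\tilde q$ satisfy
\[
v_r'=(\lambda-\alpha)\,\delta v_r,\qquad r\ge0 .
\]
If $v_r$ is holomorphic near $\lambda=\alpha$, jointly with the parameters, this identity shows that $v_{r+1}=v_r'/p'$ is holomorphic as well. By induction, all $v_r$ are holomorphic at $\alpha$.

Now fix the parameters and choose a local coordinate $\zeta$ at $\alpha$ with $p-p(\alpha)=\zeta^2$. An odd power of $\zeta$ in the Taylor series of $\tilde q$ would produce a pole of some $v_r$. Therefore $\tilde q$, $v_1$ and $v_2$ are even functions of $\zeta$.

On the other hand, $v_1=Q/P$ and $v_2=dv_1/dp$ are meromorphic on $\Sigma$. We claim that they generate its function field. Let $\pi:\Sigma\to\Sigma'$ be the covering which corresponds to the subfield $\C(v_1,v_2)$. The differential $dp=dv_1/v_2$ is a pull-back from $\Sigma'$. Its only poles are the two points $\infty_\pm$ above $\lambda=\infty$. So the fiber of $\pi$ through $\infty_+$ is contained in $\{\infty_+,\infty_-\}$. Since $v_2(\infty_\pm)=\pm4$, this fiber is a single point. Since $v_1\sim4\lambda$ has a simple pole there, $\pi$ is unramified at $\infty_+$. Hence $\pi$ has degree one, as claimed.

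It follows that $\lambda$ is a rational function of $v_1$ and $v_2$, and so is even in $\zeta$. This is impossible, because $\lambda$ is a local coordinate at $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nondeg}]
We work at points where the conclusion of Lemma \ref{coprime} holds.

(i) Suppose that $\delta(\omega+4\cM\one)=0$. By (a) and (c), $P\chi/w$ is entire. By (b) it vanishes at infinity, so $\chi=0$. By (a), $P$ divides $QA$. As $P$ and $Q$ are coprime and $\deg A<n$, we get $A=0$, that is, $\delta=0$.

(ii) Put $B=\prod_{l_j\ne0}(\lambda-\lambda_j)$. By \eqref{per} there is a unique polynomial $S$ of degree at most $n-1+\deg B$ such that the differential $\eta=S\,d\lambda/(Bw)$ satisfies
\[
\frac1{2\pi i}\oint_{\gamma_\nu}\eta=k_\nu,\qquad{\rm Res}_{\lambda_j}\eta=l_j .
\]
We have $S\ne0$. Since $\sum k_\nu+\sum l_j=0$, there is no residue at infinity. Thus
\begin{equation}\label{deg}
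\deg S\le n-2+\deg B\le n,\qquad\eta=(\eta_0\lambda^{-2}+\eta_1\lambda^{-3}+\dots)\,d\lambda .
\end{equation}
If $h$ has constant jumps, then $(h-h(E_\nu))\,\eta$ is holomorphic near $\Gamma_\nu$. Hence $\frac1{2\pi i}\oint_{\gamma_\nu}h\eta=k_\nu h(E_\nu)$. The residue theorem, applied to $p\eta$, $q\eta$ and $\chi\eta$, gives
\begin{align}
\eta_0&=\sum k_\nu p(E_\nu)+\sum l_jp(\lambda_j)\in\pi\Z,\label{r1}\\
4\eta_1&=k\cdot\omega+l\cdot\Omega,\label{r2}\\
\delta(k\cdot\omega+l\cdot\Omega)&=2\sum_{P(\alpha)=0}\frac{Q(\alpha)A(\alpha)S(\alpha)}{P'(\alpha)R(\alpha)B(\alpha)}.\label{r3}
\end{align}

Assume that $k\cdot\omega+l\cdot\Omega$ is constant. The $n$ values $A(\alpha)$ can be prescribed freely, and $Q(\alpha)\neq0$. So \eqref{r3} shows that $P$ divides $S$. By \eqref{deg}, this forces $B=(\lambda-\lambda_j)(\lambda-\lambda_{j'})$ with $j\neq j'$, and $S=\eta_0P$ with $\eta_0\ne0$. Then $\eta=\eta_0\,dp/B$, and therefore
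\[
\eta_1=\eta_0(\lambda_j+\lambda_{j'}).
\]
By \eqref{r1} and \eqref{r2}, $\eta_0$ and $\eta_1$ are constant. Hence so is $\lambda_j+\lambda_{j'}$. By \eqref{move},
\[
\frac{A(\lambda_j)}{P(\lambda_j)}+\frac{A(\lambda_{j'})}{P(\lambda_{j'})}=0\qquad\mbox{whenever }\deg A\le n-1 .
\]
As $n\ge2$, we may take $A=\lambda-\lambda_j$. This is a contradiction.
\end{proof}

\section{Appendix A: A KAM theorem}

In this appendix we prove the abstract result used in Section \ref{s:main}. Let $\J\subseteq\Z$ contain all $j$ with $|j|\ge j_0$, and let $j\mapsto\bar j$ be an involution of $\J$ which fixes these indices. Let $Z_s$ be the space of sequences $z=(z_j^+,z_j^-)_{j\in\J}$ with $\sum(1+|j|)^{2s}|z_j^\pm|^2<\infty$. Fix $N\ge1$ and write $Z=Z_N$. A vector $z$ is real if $z^-_{\bar j}=\overline{z_j^+}$ for all $j$. The symplectic form is
\[
\sum d\theta_\nu\wedge dy_\nu+\varpi_0,\qquad\varpi_0=i\sum dz_j^+\wedge dz_j^- .
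\]
Define $\nabla h$ by $d_zh=\varpi_0(\nabla h,\cdot)$, and call $\nabla^2h=d_z\nabla h$ the $z$-Hessian. Hamilton's equations are $\dot\theta=\partial_yh$, $\dot y=-\partial_\theta h$, $\dot z=\nabla h$.

\medskip

\noindent{\it Blocks:}
Each coordinate $z_j^\pm$ with $|j|<j_0$ forms a block. For $j\ge j_0$, each of the two pairs $(z_j^\pm,z_{-j}^\pm)$ forms a block. For a block $a$ put $|a|=1+|j|$ and $\Lambda^\circ_a=\pm(2\pi j)^2$.

Let $\cA$ be the Banach space of bounded operators $T$ on $Z$ for which there are scalars $t_\pm$ with
\[
\|T\|_\cA:=\|T\|+\sup_{\dim a=2}|a|\,\|T_{aa}-t_\pm\|<\infty .
\]
Here the sign is that of the block. The space $\cA$ contains all bounded operators $Z_N\to Z_{N+1}$ and $Z_{N-1}\to Z_N$. It also contains the rank one operators $\varpi_0(g,\cdot)\hat g$ with $g,\hat g\in Z$, with norm at most $C\|g\|\|\hat g\|$.

Let $\cG\subseteq\cA$ be the Banach algebra of sums $T^0+T^1$, where $T^0$ multiplies $z^\pm$ by scalars $t_\pm$, and $T^1$ is bounded both $Z_N\to Z_{N+1}$ and $Z_{N-1}\to Z_N$. Multiplication by $\cG$, from either side, is continuous on $\cA$.

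\medskip

\noindent{\it Hamiltonians:}
For $0<r\le1$ let $D(s,r)$ be the complex domain $|\im\theta|<s$, $|y|<r^2$, $\|z\|<r$. If $h$, $\nabla h$, $\nabla^2h$ are holomorphic with values in $\C$, $Z$, $\cA$, put
\[
\|h\|_{s,r}=\sup\big(r^{-2}|h|+r^{-1}\|\nabla h\|+\|\nabla^2h\|_\cA\big).
\]
The supremum is taken over $D(s,r)$ and over the complex parameter domain under consideration. A {\em jet} is a function
\[
F=F^0(\theta)+F^1(\theta)\cdot y+\varpi_0(F^2(\theta),z)+\tfrac12\varpi_0(F^3(\theta)z,z),\qquad F^3=\nabla^2F .
\]
The jet $h^T$ of $h$ is the corresponding part of its Taylor series at $y=0$, $z=0$. Cauchy's estimates and the Schwarz lemma, applied along $t\mapsto(\theta,t^2y,tz)$, give for $0<\eta\le1$
\begin{equation}\label{scale}
\|h^T\|_{s,r}\le C\|h\|_{s,r},\qquad\|h-h^T\|_{s,\eta r}\le C\eta\|h\|_{s,r},\qquad\|h\|_{s,\eta r}\le\eta^{-2}\|h\|_{s,r}.
\end{equation}

A {\em normal form} is a function $e+\omega\cdot y+\frac12\varpi_0(\cN z,z)$ whose $z$-Hessian $\cN=-i\diag(\Lambda_a)$ is block diagonal, with $\diag(\Lambda_a-\Lambda_a^\circ)\in\cA$. If it is real, the $2\times2$ blocks $\Lambda_a$ are Hermitian, and the $1\times1$ blocks with $j=\bar j$ are real.

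\begin{thm}\label{kam}
Let $H^0=e(\xi)+\xi\cdot y+\sum\Omega_j(\xi)z_j^+z_j^-$ be real, and holomorphic for $\xi$ in a complex neighborhood $O$ of $\xi_0\in\R^n$. Assume that $\Omega_j=(2\pi j)^2+c+O(1/|j|)$ uniformly on $O$, and that
\[
k\cdot\xi_0+l\cdot\Omega(\xi_0)\ne0\qquad\mbox{for all }(k,l)\ne0\mbox{ with }\textstyle\sum|l_j|\le2 .
\]
Then for every sufficiently small closed ball $\Pi\subseteq\R^n$ centered at $\xi_0$ and every $s_0>0$ there are $\mu_*,\vartheta,C>0$ with the following property.

Let $0<r\le1$, and let $h$ be real with $\|h\|_{s_0,r}\le\mu\le\mu_*$ on $O$. Then there is a closed set $\Pi_*\subseteq\Pi$ with $\meas(\Pi\setminus\Pi_*)\le C\mu^\vartheta$. For each $\xi\in\Pi_*$ there is a real symplectic map $\phi:D(s_0/4,r/2)\to D(s_0,r)$ such that the jet of $(H^0+h)\circ\phi$ is a real normal form. Its coefficients $\omega^*$ and $\cN^*=-i\diag(\Lambda^*_a)$ are $C\mu$-close to those of $H^0$, and
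\begin{equation}\label{limit}
k\cdot\omega^*\ne0\quad(k\neq0),\qquad\det(k\cdot\omega^*+\Lambda_a^*)\neq0\quad(\mbox{all }k,a).
\end{equation}
In the norm $|\theta|+r^{-2}|y|+r^{-1}\|z\|$, the map $\phi$ is $\mu^{9/10}$-close to the identity in $C^1$.
\end{thm}

We begin with two lemmas. For a jet $F$ put
\[
|F|_{s,r}=\sup_{|\im\theta|<s}\big(r^{-2}|F^0|+|F^1|+r^{-1}\|F^2\|+\|F^3\|_\cG\big),
\]
and let $\phi^t$ be its Hamiltonian flow.

\begin{Lm}\label{flow}
There is $c_0>0$ such that for $0<\sigma<\min(1,s/2)$ and complex $t$ with $|t|\,|F|_{s,r}\le c_0\sigma$, the map $\phi^t$ sends $D(s-2\sigma,r/4)$ into $D(s-\sigma,r/2)$, and
\[
\|g\circ\phi^t\|_{s-2\sigma,r/4}\le C\|g\|_{s,r}.
\]
\end{Lm}

\begin{proof}
The equations $\dot\theta=F^1(\theta)$, $\dot z=F^2+F^3z$, $\dot y=-\partial_\theta F$ can be solved in this order, and the last two are linear. Hence
\[
\phi^t(\theta,y,z)=\big(\Theta(\theta),\,Y(\theta,y,z),\,z_0(\theta)+W(\theta)z\big),
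\]
where $W$ is symplectic and each $Y_\nu$ is a jet. Cauchy's estimate for $\partial_\theta F$ and Gronwall's inequality give the inclusion of domains. They also give $\|W^{\pm1}\|_\cG\le C$, $\|\nabla Y_\nu\|\le Cr$ and $\|\nabla^2Y_\nu\|_\cG\le C$. By the chain rule,
\begin{equation}\label{chain}
\begin{aligned}
\nabla(g\circ\phi^t)&=W^{-1}\nabla g+\sum\partial_{y_\nu}g\,\nabla Y_\nu,\\
\nabla^2(g\circ\phi^t)&=W^{-1}(\nabla^2g)W+\sum\partial_{y_\nu}g\,\nabla^2Y_\nu+(\mbox{rank one terms}).
\end{aligned}
\end{equation}
The rank one terms are formed from the pairs $(W^{-1}\partial_{y_\nu}\nabla g,\ \nabla Y_\nu)$ and $(\partial_{y_\nu}\partial_{y_{\nu'}}g\,\nabla Y_\nu,\ \nabla Y_{\nu'})$. Each $y$-derivative costs a factor $Cr^{-2}$. So all terms obey the claimed bound.
\end{proof}

To state the small divisor conditions uniformly, add an auxiliary one-dimensional block $a=0$ with $\Lambda_0=0$. For a normal form $H$ put
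\[
\mathcal L_{k,a,b}T=(k\cdot\omega)T+\Lambda_aT-T\Lambda_b,\qquad\tau=2n+2 .
\]
Call $(k,a,b)$ {\em trivial} if $k=0$ and $a=b$. For a jet $g$, let $[g]$ be the $\theta$-average of $g^0+g^1\cdot y$ plus the $\theta$-average of the block diagonal quadratic part. Below, $\varkappa$ denotes exponents which depend only on $n$. The number $K$ is large enough for its powers to absorb all other constants.

\begin{Lm}\label{hom}
Let $|\omega|+\|\diag(\Lambda_a-\Lambda^\circ_a)\|_\cA\le C$. Suppose that $\|\mathcal L_{k,a,b}^{-1}\|\le2K^\tau$ for all non-trivial $(k,a,b)$ with $|k|\le K$. If the jet $g$ has only Fourier modes $|k|\le K$, then there is a unique jet $F$ with the same modes such that
\[
[F]=0,\qquad dF(X_H)=g-[g].
\]
It satisfies $|F|_{s,r}\le K^\varkappa\|g\|_{s,r}$, and it is real if $H$ and $g$ are real.
\end{Lm}

\begin{proof}
For the Fourier coefficients of $F^0,F^1$, of $F^2$ and of $F^3$, the equation amounts to inverting $i\mathcal L_{k,0,0}$, $i\mathcal L_{k,a,0}$ and $i\mathcal L_{k,a,b}$ respectively. Reality, and the symmetry of $\varpi_0(F^3\cdot,\cdot)$, follow from uniqueness. There are at most $K^\varkappa$ modes. So only the $\cG$-norm of a single coefficient $T$ of $F^3$ needs an argument. Let $S\in\cA$ be the corresponding coefficient of $g^3$.

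Let $a\neq b$. If $|\Lambda_a^\circ-\Lambda_b^\circ|\ge C'K$ with $C'$ large, a Neumann series gives $\|\mathcal L_{k,a,b}^{-1}\|\le C|\Lambda_a^\circ-\Lambda_b^\circ|^{-1}$. Otherwise we use the hypothesis. Since
\begin{equation}\label{sep}
1+|\Lambda_a^\circ-\Lambda_b^\circ|\ge C^{-1}(|a|+|b|)\,\rho_{ab},\qquad\rho_{ab}:=1+\big||a|-|b|\big|,
\end{equation}
we obtain in both cases
\[
(|a|+|b|)\,\|T_{ab}\|\le K^\varkappa\|S_{ab}\|/\rho_{ab}.
\]
Conjugate by the weights $|a|^N$, so that $S$ acts on $\ell^2$. By the Cauchy-Schwarz inequality,
\[
\sum_a\Big(\sum_b\frac{\|S_{ab}\|}{\rho_{ab}}|z_b|\Big)^2\le\sup_a\sum_b\|S_{ab}\|^2\cdot\sum_{a,b}\frac{|z_b|^2}{\rho_{ab}^2}\le C\|S\|^2\|z\|^2 .
\]
So the off-diagonal part of $T$ is bounded $Z_N\to Z_{N+1}$ and $Z_{N-1}\to Z_N$.

For $a=b$ and $k\neq0$ we have $S_{aa}=t_\pm+O(\|S\|_\cA/|a|)$ and $\mathcal L_{k,a,a}{\rm Id}=(k\cdot\omega){\rm Id}$. Hence $T_{aa}=t_\pm/(ik\cdot\omega)+O(K^\tau\|S\|_\cA/|a|)$. Thus $\|T\|_\cG\le K^\varkappa\|S\|_\cA$.
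\end{proof}

\begin{proof}[Proof of Theorem \ref{kam}]
{\it Choice of $\Pi$.} After shrinking $O$, the $\Omega_j$ have a common Lipschitz constant. Let $k_*$ be large in terms of this constant and $n$. For real $\xi$ and a real normal form, the operator $\mathcal L_{k,a,b}$ is normal. Its eigenvalues, the {\em divisors}, are $k\cdot\omega+\alpha-\beta$, where $\alpha$ and $\beta$ are eigenvalues of $\Lambda_a$ and $\Lambda_b$.

For $H^0$ at $\xi_0$, the non-trivial divisors with $|k|\le k_*$ do not vanish. They are in fact bounded away from zero. For $a\ne b$ this follows from \eqref{sep}, and for $a=b$ from $\Omega_j-\Omega_{-j}\to0$. Choose $\Pi$ so small that they remain bounded away from zero on $\Pi$.

\medskip

{\it The iteration.} Put $\mu_0=\mu$, $r_0=r$ and
\[
\mu_{m+1}=\mu_m^{5/4},\quad\eta_m=\mu_m^{1/3},\quad r_{m+1}=\eta_mr_m,\quad s_m=\tfrac12s_0(1+2^{-m}),
\]
\[
\sigma_m=\tfrac13(s_m-s_{m+1}),\quad K_m=\mu_m^{-\vartheta},\quad\rho_m=K_m^{-\tau-2}.
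\]
We may assume $s_0\le1$. We choose $\vartheta$ so small that every power $K_m^\varkappa$ below is at most $\mu_m^{-1/20}$. For $\mu$ small we have $\sigma_m^{-1}\le K_m^{1/2}$ for all $m$.

Start with $\Pi_0=\Pi$, a fixed complex neighborhood $O_0$ of $\Pi$, and $h^0=h$. Suppose that we have a real normal form $H^m$ and a real function $h^m$, both holomorphic on a neighborhood $O_m$ of a closed set $\Pi_m$, with $\|h^m\|_{s_m,r_m}\le\mu_m$. Suppose also that the coefficients $\omega$ and $\cN$ of $H^m-H^0$ are $O(\mu)$ on $O_m$, with Lipschitz constants $O(\mu^{1/2})$. For $\cN$ we use the norm of $\cA$.

Let $\Pi_{m+1}$ be the set of $\xi\in\Pi_m$ at which all non-trivial divisors of $H^m$ with $|k|\le K_m$ have modulus at least $K_m^{-\tau}$. Let $O_{m+1}$ be its complex $\rho_m$-neighborhood. Moving from $\Pi_{m+1}$ into $O_{m+1}$ changes $\mathcal L_{k,a,b}$ by at most $CK_m\rho_m\le\frac12K_m^{-\tau}$. So Lemma \ref{hom} applies on $O_{m+1}$.

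We drop the index $m$ from the numerical parameters. Let $g$ be the part of $(h^m)^T$ with Fourier modes $|k|\le K$, and let $F$ be given by Lemma \ref{hom}. Then $\|g\|_{s,r}+|F|_{s,r}\le K^\varkappa\mu$. Put $\hat g=[g]-g$. Since $\frac d{dt}H^m\circ\phi^t=\hat g\circ\phi^t$, we have
\[
(H^m+h^m)\circ\phi^1=H^{m+1}+h^{m+1},\qquad H^{m+1}=H^m+[g],
\]
\[
h^{m+1}=(h^m-g)\circ\phi^1+(g\circ\phi^1-g)+\int_0^1(\hat g\circ\phi^t-\hat g)\,dt .
\]
The Fourier tail $(h^m)^T-g$ has norm at most $\mu^2$ on $D(s-\sigma,r)$, because $K\sigma\ge K^{1/2}$. By \eqref{scale},
\[
\|h^m-g\|_{s-\sigma,4\eta r}\le C(\eta\mu+\eta^{-2}\mu^2).
\]
Since $|F|_{s,4\eta r}\le\eta^{-2}K^\varkappa\mu\le c_0\sigma$, Lemma \ref{flow} gives the same bound for the first term of $h^{m+1}$ on $D(s-3\sigma,\eta r)$.

For the other two terms, apply Lemma \ref{flow} on $D(s,r)$ for all complex $|t|\le c_0\sigma/|F|_{s,r}$. The Schwarz lemma in $t$ bounds them by $K^\varkappa\mu^2$ on $D(s-2\sigma,r/4)$. Altogether,
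\[
\|h^{m+1}\|_{s_{m+1},r_{m+1}}\le K^\varkappa(\eta\mu+\eta^{-2}\mu^2)\le\mu_{m+1}.
\]
The coefficients of $[g]$ are holomorphic and $O(\mu_m)$ on $O_m$. By Cauchy's estimate, their Lipschitz constants on $O_{m+1}$ are at most $K_m^\varkappa\mu_m$. Summing over $m$ closes the induction.

\medskip

{\it The excluded parameters.} Divisors with $|k|\le k_*$ exclude nothing, by the choice of $\Pi$. Let $k_*<|k|\le K=K_m$. The ordered eigenvalues of a Hermitian matrix are Lipschitz functions of the matrix. Hence, between two points of $\Pi_m$ on a line parallel to $k$, the real part of a divisor changes by at least their distance. By Fubini's theorem, the set where a given divisor has modulus less than $t$ has measure at most $Ct$.

By \eqref{sep}, only $CK^2$ pairs $a\neq b$ can give a small divisor. There are $CK^{n+1}$ pairs $a=b$ with $|a|\le K^{n+1}$. Summed over $k$, these pairs exclude measure at most $CK^{2n+1-\tau}=C/K$.

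If $a=b$ and $|a|>K^{n+1}$, the two eigenvalues of $\Lambda_a$ differ by at most $CK^{-n-1}$. A small divisor then forces $|k\cdot\omega|\le CK^{-n-1}$, a condition which does not involve $a$. Summed over $k$, this again excludes measure at most $C/K$. Therefore $\Pi_*=\bigcap\Pi_m$ satisfies
\[
\meas(\Pi\setminus\Pi_*)\le C\sum_mK_m^{-1}\le C\mu_0^\vartheta .
\]

\medskip

{\it Convergence.} Let $\xi\in\Pi_*$, and let $\phi_m$ be the map $\phi^1$ of step $m$. It is polynomial in $(y,z)$, and the corresponding jet satisfies $|F|_{s_m,r_0}\le|F|_{s_m,r_m}$. So $\phi_m$ is defined on the fixed convex domain $D(s_0/2,r_0)$. There it is $K_m^\varkappa\mu_m$-close to the identity in $C^1$, in the norm of the theorem. Hence $\phi_0\circ\dots\circ\phi_m$ converges on $D(s_0/4,r_0/2)$ to a symplectic map $\phi$ with the stated bound.

The coefficients of $(h^m)^T$ tend to zero. So the jet of $(H^0+h)\circ\phi$ is $\lim H^m$. Finally, after step $m$ a divisor with $|k|\le K_m$ changes by at most $CK_m\mu_m<K_m^{-\tau}$. This gives \eqref{limit}.
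\end{proof}

\section{Appendix B: Examples}

In this appendix we show that the hypothesis $n\ge2$ in Theorem \ref{nondeg} is needed, and that Theorem \ref{main} covers highly unstable tori.

\medskip

\noindent{\it Plane waves:}
For the constant potential $u=a>0$ with $a\notin\pi\Z$ one has
\[
R=\lambda^2+a^2,\qquad p=w,\qquad q=2\lambda w-a^2 .
\]
For large $|j|$ the double eigenvalues satisfy $w(\lambda_j)=\pi j$ and $\lambda_{-j}=-\lambda_j$. Hence $\Omega_j=\Omega_{-j}$ for all $a$, and Theorem \ref{nondeg}(ii) fails for $n=1$. This is the case in which $\lambda_j+\lambda_{j'}$ is constant, met at the end of Section \ref{s:nondeg}.

\medskip

\noindent{\it Unstable families:}
Standard $n$-gap potentials exist near zero for every $n$, by \cite{KLTZ}. Rescaling them gives unstable ones.

\begin{pr}
For every $n\ge2$, the function $d$ is unbounded on $\cB_n$.
\end{pr}

\begin{proof}
By Lemma \ref{coprime} there is an open subset of $\cB_n$ on which the roots $\alpha$ of $P$ are simple. There $\delta\big(p(\alpha)\big)=A(\alpha)/w(\alpha)$, so no critical value $p(\alpha)$ is constant. We can therefore choose a regular $n$-gap potential $u$ with $p(\alpha)\notin\pi\mathbb Q$ for every root $\alpha$.

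For an integer $\ell\ge1$, the potential $\ell u(\ell x)$ has Floquet matrix $M(\lambda/\ell)^\ell$ and discriminant $2\cos\big(\ell p(\lambda/\ell)\big)$. By the choice of $u$, it is again a regular $n$-gap potential. The function $p-p(E_1)$ is a local coordinate on $\Sigma$ at the non-real point $E_1$. So the number of points near $E_1$ at which $\ell p\in\pi\Z$ tends to infinity with $\ell$. Apart from $E_1$ itself, these points give non-real double eigenvalues.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BBEIM} E. Belokolos, A. Bobenko, V. Enol'skii, A. Its, V. Matveev, {\em Algebro-geometric approach to nonlinear integrable equations}, Springer, 1994.
\bibitem{BB} M. Berti, P. Bolle, A Nash-Moser approach to KAM theory, Fields Inst. Commun. 75 (2015).
\bibitem{BKM} M. Berti, T. Kappeler, R. Montalto, {\em Large KAM tori for perturbations of the defocusing NLS equation}, Ast\'erisque 403 (2018); arXiv:1603.09252.
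\bibitem{BK} R. Bikbaev, S. Kuksin, On the parametrization of finite-gap solutions by frequency and wavenumber vectors and a theorem of I. Krichever, Lett. Math. Phys. 28 (1993).
\bibitem{Bo} J. Bourgain, Quasi-periodic solutions of Hamiltonian perturbations of 2D linear Schr\"odinger equations, Ann. of Math. 148 (1998).
\bibitem{CY} L. Chierchia, J. You, KAM tori for 1D nonlinear wave equations with periodic boundary conditions, Comm. Math. Phys. 211 (2000).
\bibitem{EK} L. H. Eliasson, S. Kuksin, KAM for the nonlinear Schr\"odinger equation, Ann. of Math. 172 (2010).
\bibitem{EFM} N. Ercolani, M. G. Forest, D. McLaughlin, Geometry of the modulational instability III, Physica D 43 (1990).
\bibitem{GY} J. Geng, J. You, A KAM theorem for one dimensional Schr\"odinger equation with periodic boundary conditions, J. Differential Equations 209 (2005).
\bibitem{GK} B. Gr\'ebert, T. Kappeler, Perturbations of the defocusing nonlinear Schr\"odinger equation, Milan J. Math. 71 (2003).
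\bibitem{GS} P. Grinevich, M. Schmidt, Period preserving nonisospectral flows and the moduli space of periodic solutions of soliton equations, Physica D 87 (1995).
\bibitem{IK} A. Its, V. Kotlyarov, Explicit formulas for solutions of a nonlinear Schr\"odinger equation, Dokl. Akad. Nauk Ukrain. SSR Ser. A (1976).
\bibitem{KLi} T. Kappeler, Z. Liang, A KAM theorem for the defocusing NLS equation, J. Differential Equations 252 (2012).
\bibitem{KLT} T. Kappeler, P. Lohrmann, P. Topalov, Generic non-selfadjoint Zakharov-Shabat operators, Math. Ann. 359 (2014).
\bibitem{KLTZ} T. Kappeler, P. Lohrmann, P. Topalov, N. T. Zung, Birkhoff coordinates for the focusing NLS equation, Comm. Math. Phys. 285 (2009).
\bibitem{KP} T. Kappeler, J. P\"oschel, {\em KdV \& KAM}, Springer, 2003.
\bibitem{KT} T. Kappeler, P. Topalov, Arnold-Liouville theorem for integrable PDEs: a case study of the focusing NLS equation, arXiv:2002.11638.
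\bibitem{KS} V. Kotlyarov, D. Shepelsky, Planar unimodular Baker-Akhiezer function for the nonlinear Schr\"odinger equation, Ann. Math. Sci. Appl. 2 (2017).
\bibitem{Kr} I. Krichever, Perturbation theory in periodic problems for two-dimensional integrable systems, Sov. Sci. Rev. C 9 (1992).
\bibitem{Ku} S. Kuksin, {\em Analysis of Hamiltonian PDEs}, Oxford University Press, 2000.
\bibitem{KuP} S. Kuksin, J. P\"oschel, Invariant Cantor manifolds of quasi-periodic oscillations for a nonlinear Schr\"odinger equation, Ann. of Math. 143 (1996).
\bibitem{LM} Y. Li, D. McLaughlin, Morse and Melnikov functions for NLS PDE's, Comm. Math. Phys. 162 (1994).
\bibitem{Po} J. P\"oschel, A KAM-theorem for some nonlinear partial differential equations, Ann. Scuola Norm. Sup. Pisa 23 (1996).
\bibitem{Pr} E. Previato, Hyperelliptic quasi-periodic and soliton solutions of the nonlinear Schr\"odinger equation, Duke Math. J. 52 (1985).
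\end{thebibliography}

\end{document}
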